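\documentclass[amsmath,amssymb,reprint,aps,prx,longbibliography]{revtex4-1}
\usepackage[colorlinks]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Optimal quantum advantage for approximate spin glass optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the cost of approximately optimizing the Sherrington-Kirkpatrick (SK) model scales with the number of spins $N$ when the couplings can be queried in superposition. We construct a quantum algorithm that comes within $\epsilon$ of the Parisi energy using $O(N^{3/2}\epsilon^{-1}\sqrt{\log(1/\epsilon)})$ queries, and as many gates up to logarithms in $N$. The best known classical algorithm takes $O(N^2/\epsilon)$ operations. The exponent $3/2$ is optimal: no quantum algorithm with $T$ queries lowers the energy per spin by more than $O((T/N^{3/2})^{1/3})$, and this cube-root law is attained. Classical algorithms are limited to $O(\sqrt{T}/N)$. Reaching any fixed fraction of the ground state energy therefore takes $\Theta(N^{3/2})$ quantum queries but $\Theta(N^2)$ classical ones.
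\end{abstract}

\maketitle

\emph{Introduction --}~Optimization is among the most frequently proposed uses of a quantum computer, with quantum annealing~\cite{albash} and the quantum approximate optimization algorithm (QAOA)~\cite{farhi} as the best studied candidates. Whether a speedup exists on natural random problems is hard to decide. It takes a guarantee for one quantum algorithm together with a limit on all classical ones.

The standard test case is the Sherrington-Kirkpatrick (SK) model of $N$ spins $\sigma_i=\pm1$,
\begin{equation}
H_c(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j ,
\end{equation}
with independent couplings $J_{ij}\sim\mathcal N(0,1/N)$. We write $\cE(\sigma)=-H_c(\sigma)/N$, whose maximum tends to the Parisi value $P=0.7631\ldots$~\cite{parisi,ac}. Incremental message passing comes within $\epsilon$ of $P$ in $C(\epsilon)N^2$ operations~\cite{montanari,ams}, and Herman \emph{et al.}\ recently reduced this to $O(N^2/\epsilon)$~\cite{herman}. The QAOA also converges to $P$~\cite{oaiqaoa}. That proof gives no rate, while numerics suggest a depth $p\sim\epsilon^{-1.13}$~\cite{spinboson}, with $N(N-1)/2$ two-qubit gates per layer.

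Sels and Morone~\cite{sels} found numerically that a semiclassical version of the QAOA outperforms the quantum circuit. They inferred a cost $O(N^2\epsilon^{-1}\log\epsilon^{-1})$ for both, and hence no quantum advantage. One may ask whether this verdict belongs to the problem or only to circuits that visit every coupling. Here we answer that question in the query model, for all algorithms. In short, $N^{3/2}$ quantum queries are sufficient and necessary, with an almost linear dependence on $1/\epsilon$, whereas any classical algorithm must read a finite fraction of the couplings.

The scale $N^{3/2}$ has appeared in related settings. Quantum solvers for the semidefinite relaxation of the SK model run in about this time~\cite{brandao}, but the standard rounding only guarantees $\cE=2/\pi$. Simulating $H_c$ by qubitization takes about $N^{3/2}$ steps per unit angle~\cite{sanders}, which applies to the QAOA, but Ref.~\cite{oaiqaoa} does not bound the total angle. Closest to our work, Chen, Gily\'en and de Wolf~\cite{cgw} find the top eigenvector of a gapped matrix in time $N^{3/2+o(1)}$ with a noisy power method, and prove a nearly matching lower bound by planting a spike. Our problem is nonlinear and gapless, and it has no planted solution, so both directions need different arguments.

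\emph{Setup --}~A quantum query is the unitary $|i,j,y\rangle\mapsto|i,j,y\oplus J_{ij}\rangle$, and a classical query reads one coupling. Our algorithms need the couplings and gates to $O(\log N)$ bits, while the lower bounds allow any precision. We take $N\to\infty$ at fixed $\epsilon$. We write $A=-J$ for the symmetric matrix with zero diagonal, and $C,c$ for positive absolute constants.

We need one input from spin glass theory. Let $\gamma$ minimize the zero-temperature Parisi functional~\cite{ac}, so that $P=\Phi(0,0)-\frac12\int_0^1t\gamma(t)dt$, where $\Phi_t+\frac12(\Phi_{xx}+\gamma\Phi_x^2)=0$ and $\Phi(1,x)=|x|$. Given a Brownian motion $B$, set
\begin{equation}
dX_t=\gamma(t)m_t\,dt+dB_t,\qquad m_t=\Phi_x(t,X_t),
\end{equation}
with $X_0=0$. Then $m_t$ is a martingale in $[-1,1]$, adapted to $B$, with $m_0=0$ and $m_1X_1=|X_1|$~\cite{ams}. One has $\E m_t^2=t$ on the support of $d\gamma$~\cite{chl}, and this support was recently shown to be all of $[0,1)$~\cite{hbchen,oaisupport}. It\^o's formula gives $\Phi(0,0)=\E|X_1|-\frac12\int\gamma\,\E m_t^2$, and the martingale property gives $\E|X_1|=\E[m_1B_1]+\int\gamma\,\E m_t^2$. Hence
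\begin{equation}
\E m_t^2=t,\qquad \E[m_1B_1]=P .
\label{eq:parisi}
\end{equation}

The quantum part of the algorithm is a noisy matrix-vector product. It takes a known vector $\mathbf x$ with $|\mathbf x|^2/N\to v>0$, a noise level $s>0$ and a parameter $R\ge1$. For row $i$, put $y_j=\sqrt{N/v}\,A_{ij}x_j$ and $\phi_j=\arctan y_j$. With $|u\rangle$ the uniform superposition over $j$, consider the Grover operator with complex phases of Kothari and O'Donnell~\cite{ko},
\begin{equation}
U=(2|u\rangle\langle u|-1)D,\qquad D=\mathrm{diag}(e^{2i\phi_j}),
\end{equation}
which costs two queries. We run phase estimation on $|u\rangle$ with a nearly Gaussian window, as in Ref.~\cite{cgw}. The power $U^k$, $0\le k\le 2K$, is applied with amplitude proportional to $h(k/K-1)$, where
\begin{equation}
h(t)=\big(e^{-R^2t^2}-e^{-R^2}\big)_+,\quad K=\lceil R\sqrt{Nv}/s\rceil .
\end{equation}
The control register is then measured in a Fourier basis with a uniformly random offset, which gives an angle $\hat\theta\in[-\pi,\pi)$. If $|\hat\theta|\le N^{-1/4}$, we report $\sqrt{Nv}\,\hat\theta$ as entry $i$. Otherwise we try again, and report $0$ after $\lceil\log N\rceil$ failures. We abort if the rows together need more than $3N$ runs, so one product costs at most $12NK$ queries.

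The classical part is a message passing iteration, which we specify through a model for a single site. Fix an integer $n$, and let $I$ range over the dyadic blocks $\{q2^j,\dots,(q+1)2^j-1\}$ contained in $\{0,\dots,n-2\}$. There are fewer than $2n$ blocks. The site holds a Gaussian seed $\omega$ and observes
\begin{equation}
Y_I=\sum_{l\in I}g_l+s_I\zeta_I,\qquad s_I^2=\tfrac14|I|^{-1/2},
\label{eq:site}
\end{equation}
where the $g_l$ are standard Gaussians, the $\zeta_I$ are identically distributed noises, and all are independent. This is the binary-tree scheme for noisy running sums known from differential privacy~\cite{dwork,chan}. Call a function \emph{$k$-adapted} if it depends only on $\omega$ and on the $Y_I$ with $I\subset\{0,\dots,k-1\}$. A \emph{rule} consists of orthonormal functions $f_0,\dots,f_{n-2}$, with $f_k$ being $k$-adapted, and an $(n-1)$-adapted function $F$ with values in $[-1,1]$. Its value is
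\begin{equation}
\cE_*=\sum_{k=0}^{n-2}\E[Ff_k]\,\E[Fg_k].
\label{eq:value}
\end{equation}

To run a rule, give each site an independent seed. At step $k=0,\dots,n-2$, form $\mathbf x^k$ by applying $f_k$ to the data of each site. For every block $I$ that ends at $k$, compute the noisy product of $A$ with $\sum_{l\in I}\mathbf x^l$, using $v=|I|$ and $s=s_I$. Subtract the Onsager term $\sum_{l\in I}\sum_{r<l}\E[f_lg_r]\,\mathbf x^r$, and store entry $i$ of the result as $Y_I$ at site $i$. Finally, draw the spins independently with means given by $F$. Like QAOA angles, the rule is fixed in advance and depends on neither $N$ nor $J$.

\emph{Results --}~We prove three statements.

(i) For every $\epsilon\in(0,1/2)$ there is a rule for which the algorithm returns $\cE(\sigma)\ge P-\epsilon$, with probability tending to one, using
\begin{equation}
T\le C\,N^{3/2}\,\epsilon^{-1}\sqrt{\log(1/\epsilon)}
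\label{eq:upper}
\end{equation}
queries. It also uses $T\,\mathrm{polylog}\,N$ gates, $N\,\mathrm{polylog}\,N$ qubits and $nN$ evaluations of the functions in the rule.

(ii) For all $N\ge3$ and $T\ge1$, every algorithm making $T$ queries obeys
\begin{align}
\E\,\cE(\sigma)&\le C\,\big(T/N^{3/2}\big)^{1/3} &&\text{(quantum)},\label{eq:qlower}\\
\E\,\cE(\sigma)&\le \sqrt{2T\log2}\,/N &&\text{(classical)}.\label{eq:clower}
\end{align}

(iii) For every fixed $\tau\in(0,1]$ and large $N$, a quantum algorithm with at most $\tau N^{3/2}$ queries achieves $\E\,\cE(\sigma)\ge c\,\tau^{1/3}$.

Only (i) uses the full-support theorem behind Eq.~\eqref{eq:parisi}.

To establish (i), we first identify the noise in the product. A bound on its size is not enough, because the iteration could amplify errors that are correlated with $J$. Call a vector $\boldsymbol\rho$ \emph{negligible} if $N^{-1}\sum_i\min(1,\rho_i^2)\to0$ in probability. Suppose that the entries of $\mathbf x$, which may depend on $J$, are bounded independently of $N$. We claim that the product returns
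\begin{equation}
A\mathbf x+s\boldsymbol\zeta+\boldsymbol\rho ,
\label{eq:product}
\end{equation}
where $\boldsymbol\rho$ is negligible and the $\zeta_i$ are i.i.d., independent of $J$ and of all earlier outcomes. Their law $\nu_R$ has density proportional to $|\hat h(R\zeta)|^2$, with $\hat h$ the Fourier transform of $h$.

Write $\langle\cdot\rangle$ for the average over $j$, so that $\langle y\rangle=(A\mathbf x)_i/\sqrt{Nv}$. With probability tending to one, $\|A\|=O(1)$, all $|y_j|$ are $O(\sqrt{\log N})$, and the Wigner matrix with entries $A_{ij}^2-1/N$ has norm $O(N^{-1/2})$. By Markov's inequality, all but $O(N^{2/3})$ rows are then \emph{good}, meaning that $|(A\mathbf x)_i|\le N^{1/6}$ and $\langle y^2\rangle=1+o(1)$ uniformly.

Fix a good row and let $|\theta|\le1/\log N$. The eigenvalue equation $U\psi=e^{i\theta}\psi$ reads
\begin{equation}
(D+e^{i\theta})\psi=2|u\rangle\langle u|D|\psi\rangle ,
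\end{equation}
and $D+e^{i\theta}$ is invertible. Any solution is therefore proportional to $\psi_j=1-i\tan(\phi_j-\theta/2)$, and this vector is a solution exactly when $\langle\tan(\phi-\theta/2)\rangle=0$. With $\lambda=\tan(\theta/2)$, the condition becomes
\begin{equation}
\langle y\rangle=\lambda\Big\langle\frac{1+y^2}{1+\lambda y}\Big\rangle .
\end{equation}
In our range the right side is strictly increasing in $\lambda$ and equals $\lambda(2+o(1))$. So there is exactly one such eigenphase, $\theta=(1+o(1))\langle y\rangle=O(N^{-1/3})$. Its weight in $|u\rangle$ is $1/(1+\langle\tan^2(\phi-\theta/2)\rangle)=\frac12+o(1)$.

For an eigenphase $\theta'$, the outcome $\hat\theta$ has density proportional to $|\sum_kh(k/K-1)e^{ik(\theta'-\hat\theta)}|^2$. By convergence of Riemann sums and Parseval's identity, $K(\hat\theta-\theta')/R$ converges in law to $\nu_R$, with the difference taken modulo $2\pi$. Since $K$ is of order $\sqrt N$, the eigenphase $\theta$ is accepted with probability $1-o(1)$, and any other with probability $o(1)$. The total number of runs is thus $(2+o(1))N$, and aborting has vanishing probability. Given $J$ and the past, the rows are independent. For good rows the output minus $(1+o(1))(A\mathbf x)_i$ converges in law, uniformly, to $s\zeta$ with $\zeta\sim\nu_R$. Generating both from one fresh uniform variable per row, through their quantile functions, proves Eq.~\eqref{eq:product}.

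The law $\nu_R$ has finite variance because $h'$ is square integrable. The untruncated window $e^{-R^2t^2}$ would give exactly $\mathcal N(0,1)$. It has squared $L^2$ norm $\sqrt{\pi/2}/R$, and its squared distance from $h$ is at most $3e^{-2R^2}$. Plancherel's theorem then bounds the total variation distance:
\begin{equation}
d_{\rm TV}\big(\nu_R,\mathcal N(0,1)\big)\le4\sqrt R\,e^{-R^2}.
\label{eq:tv}
\end{equation}

Next we show that the algorithm attains the value of its rule. Take $\zeta_I\sim\nu_R$ in Eq.~\eqref{eq:site}, a finite-dimensional seed, and a rule made of bounded Lipschitz functions. We use state evolution in the following form~\cite{jm,bmn,mw}. Let $G$ be a GOE matrix with off-diagonal variance $1/N$. Let $\xi_i$ be i.i.d.\ vectors with finite variance, independent of $G$. For Lipschitz functions $\varphi_k$ acting site by site, define
\begin{equation}
\begin{split}
\mathbf x^k&=\varphi_k(\mathbf z^0,\dots,\mathbf z^{k-1},\boldsymbol\xi),\\
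\mathbf z^k&=G\mathbf x^k-\sum_{l<k}\E[\partial_l\varphi_k]\,\mathbf x^l .
\end{split}
\label{eq:amp}
\end{equation}
Then the empirical law of $(z_i^0,\dots,z_i^k,\xi_i)$ converges in probability, in the Wasserstein-2 distance, to the law of $(g_0,\dots,g_k,\xi)$. Here $g$ is a centered Gaussian vector independent of $\xi$, with $\E[g_kg_l]=\E[\varphi_k\varphi_l]$, and all expectations refer to this limit.

We apply this with $G$ equal to $A$ plus an independent GOE diagonal, $\xi=(\omega,(\zeta_I)_I)$, and $\varphi_k$ equal to $f_k$ evaluated at $Y_I=\sum_{l\in I}z^l+s_I\zeta_I$. Orthonormality makes the $g_k$ independent standard Gaussians, and Gaussian integration by parts gives $\E[\partial_l\varphi_k]=\E[f_kg_l]$. A bounded Lipschitz function turns negligible errors into errors of Euclidean norm $o(\sqrt N)$. Also, $\|A\|=O(1)$ and $\|G-A\|=o(1)$. Induction on $k$ therefore shows that the vectors $\mathbf x^k$ of the algorithm are within $o(\sqrt N)$ of those in Eq.~\eqref{eq:amp}. In particular $|\sum_{l\in I}\mathbf x^l|^2/N\to|I|$, as Eq.~\eqref{eq:product} requires.

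For the analysis only, append a step with $\varphi_{n-1}=F$, and call its input vector $\mathbf x$. Its field $g_{n-1}$ equals $\sum_k\E[Ff_k]g_k$ plus an independent centered term, so
\begin{equation}
\frac{\mathbf x\cdot A\mathbf x}{N}\to\E[Fg_{n-1}]+\sum_{k=0}^{n-2}\E[Fg_k]\,\E[Ff_k]=2\cE_* .
\end{equation}
Independent rounding preserves the mean of $H_c$ and adds a variance $O(N)$. Hence $\cE(\sigma)\to\cE_*$ in probability.

It remains to find a good rule. Suppose first that the $\zeta_I$ are standard Gaussians, and drop the Lipschitz and finite-seed requirements. Let $S_k=\sum_{l<k}g_l$, and let $\hat S_k$ be its conditional expectation given the blocks inside $\{0,\dots,k-1\}$. This interval is a disjoint union of blocks of distinct lengths, so
\begin{equation}
\E(S_k-\hat S_k)^2\le\tfrac14\sum_{j\ge0}2^{-j/2}<1 .
\end{equation}
The $\hat S_k$ thus form a Gaussian martingale with variances $v_k\in[k-1,k]$. Although each measurement is noisy, the error in the running sum does not accumulate.

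Interpolate this martingale with Brownian bridges taken from the seed. (A similar filling-in lets Ref.~\cite{herman} use one exact product for many time steps.) We obtain a Brownian motion $\beta$ with $\beta(v_k)=\hat S_k$, whose path up to time $v_k$ is $k$-adapted. Now take $B$ on $[0,2/n]$ from an independent part of the seed, and continue it by
\begin{equation}
B_{(2+r)/n}=B_{2/n}+\beta(r)/\sqrt n,\qquad 0\le r\le n-2 .
\end{equation}
Since $v_k\ge k-1$, the path of $B$ up to time $(k+1)/n$ is $k$-adapted. We may therefore choose
\begin{equation}
f_k=\sqrt n\,\big(m_{(k+1)/n}-m_{k/n}\big),\qquad F=m_1 .
\end{equation}
By Eq.~\eqref{eq:parisi} the $f_k$ are orthonormal and $\E[Ff_k]=1/\sqrt n$, so $\cE_*=\E[m_1S_{n-1}]/\sqrt n$. Both $S_{n-1}-\hat S_{n-1}$ and $\beta(v_{n-1})-\beta(n-2)$ are centered and independent of $B$. Hence
\begin{equation}
\begin{split}
\cE_*&=\E[m_1(B_1-B_{2/n})]\\
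&=P-\E[m_{2/n}B_{2/n}]\ \ge\ P-2/n ,
\end{split}
\end{equation}
where the last step is the Cauchy-Schwarz inequality.

To return to the true noise, take $R^2=6\log n$ with $n$ larger than an absolute constant. Then the distance in Eq.~\eqref{eq:tv} is at most $n^{-4}$, and the two site models can be coupled to agree outside an event of probability $2n^{-3}$. Since $|f_k|\le2\sqrt n$, the Gram matrix of the $f_k$ under the true noise is entrywise within $16n^{-2}$ of the identity. Approximate $f_k$ and $F$, to accuracy $n^{-3}$ in $L^2$, by bounded Lipschitz functions with the same adaptedness and a finite-dimensional seed, keeping $|F|\le1$. Then apply Gram-Schmidt to the $f_k$ in their natural order, which produces a valid rule.

The Gram matrix has no eigenvalue below $1/2$, so the projection of $f_k$ onto its predecessors has norm at most $Cn^{-3/2}$. In the coupling, each $f_k$ has therefore moved by at most $Cn^{-3/2}$ in $L^2$ during orthonormalization. Counting the change of noise as well, the vector $(\E[Ff_k])_k$ moves by at most $C/n$ in Euclidean norm. The function $F$ moves by at most $Cn^{-3/2}$ in $L^2$, and by Bessel's inequality so does the vector $(\E[Fg_k])_k$. Both vectors have norm at most one, so the new rule has $\cE_*\ge P-C/n$.

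Finally, a block of length $2^j$ has $\sqrt v/s=2\cdot2^{3j/4}$, and there are at most $n/2^j$ such blocks. The number of queries is
\begin{equation}
T\le CRN^{3/2}\sum_{j\ge0}\frac{n}{2^j}\,2^{3j/4}\le C'nRN^{3/2}.
\end{equation}
Taking $n$ to be a large multiple of $1/\epsilon$ gives Eq.~\eqref{eq:upper}. For the gate count, run the $N$ rows in parallel, in at most $\lceil\log N\rceil$ passes per product. One application of all the operators $U$ needs $N$ lookups of $x_j$ at superposed addresses. A reversible sorting network performs them together with $N\,\mathrm{polylog}\,N$ gates and qubits~\cite{beals}. Preparing a window costs $K\,\mathrm{polylog}\,N$ gates per row. No quantum random access memory is needed beyond the oracle for $J$, and (i) is proved.

We turn to the lower bounds. Label the pairs by $\alpha=\{i,j\}$ and write $\sigma_\alpha=\sigma_i\sigma_j$. A classical algorithm reveals $T$ distinct couplings $J_{\alpha_1},\dots,J_{\alpha_T}$, each independent of the previous answers. The unread couplings have conditional mean zero and do not contribute to $\E H_c$. For every fixed $\sigma$, the sum $\sum_kJ_{\alpha_k}\sigma_{\alpha_k}$ is $\mathcal N(0,T/N)$. The expected maximum of $2^N$ such variables is at most $\sqrt{2T\log2}$, which is Eq.~\eqref{eq:clower}.

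For quantum algorithms, consider first independent uniform signs $\chi_\alpha=\pm1$ and fixed weights $0\le w_\alpha\le\Lambda$, with $W^2=\sum_\alpha w_\alpha^2>0$. We claim that an algorithm making $T$ queries to $\chi$ satisfies
\begin{equation}
\E\sum_\alpha w_\alpha\chi_\alpha\sigma_\alpha\le5\,(\Lambda TNW^2)^{1/3}.
\label{eq:weighted}
\end{equation}
The idea is that a large gain requires many quanta in a collective mode of the couplings, and that queries create such quanta slowly.

Defer all measurements, and let $\Pi_\sigma$ be the final projectors. As in the recording method~\cite{zhandry}, regard the final state as a unit vector $\Psi$ in $L^2(\chi)\otimes\mathcal H$, where $\mathcal H$ is the workspace. Let $a_\alpha$ remove the factor $\chi_\alpha$ from a monomial, and annihilate monomials without it. Multiplication by $\chi_\alpha$ is $a_\alpha+a_\alpha^\dagger$, and $Z_\alpha=[a_\alpha,a_\alpha^\dagger]$ has eigenvalues $\pm1$. Define
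\begin{equation}
b_\sigma=\sum_\alpha w_\alpha\sigma_\alpha a_\alpha,\quad
b=\sum_\sigma b_\sigma\otimes\Pi_\sigma,\quad
u_k=\|b^k\Psi\| .
\end{equation}
The left side of Eq.~\eqref{eq:weighted} equals $\langle\Psi|b+b^\dagger|\Psi\rangle\le2u_1$. We bound $u_1$ in three steps.

First fix $\sigma$. Any query has the form $O=\sum_\alpha|\alpha\rangle\langle\alpha|\otimes(V_\alpha+\chi_\alpha V'_\alpha)$ with $\|V'_\alpha\|\le1$, possibly with an idle branch. Since $[a_\alpha,Z_\alpha]=-2a_\alpha$,
\begin{equation}
e^{zb_\sigma}\chi_\alpha e^{-zb_\sigma}=\chi_\alpha+zw_\alpha\sigma_\alpha Z_\alpha-z^2w_\alpha^2a_\alpha .
\end{equation}
Thus $e^{zb_\sigma}Oe^{-zb_\sigma}$ is a quadratic in $z$ whose coefficients have norms at most $1$, $\Lambda$ and $\Lambda^2$. The other gates commute with $b_\sigma$, and $b_\sigma$ annihilates the initial state. The Taylor coefficients of $e^{zb_\sigma}\Psi$ are therefore bounded in norm by those of $(1+\Lambda z+\Lambda^2z^2)^T$, and hence by those of $e^{\sqrt2\Lambda Tz}$. For every integer $m\ge1$ this gives
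\begin{equation}
\|b_\sigma^m\Psi\|\le(\sqrt2\,\Lambda T)^m .
\label{eq:fixed}
\end{equation}

Second, let the algorithm choose $\sigma$. A union bound over all $2^N$ outputs would be too costly. Instead, expand $b_\sigma^m=\sum_QM_Q\prod_{i\in Q}\sigma_i$, where $Q$ runs over sets of at most $2m$ sites and the operators $M_Q$ act only on $L^2(\chi)$. For $2m\le N$, the number of such sets is $d\le(eN/2m)^{2m}$. The Cauchy-Schwarz and Parseval relations give
\begin{equation}
\begin{split}
u_m^2&=\sum_\sigma\|\Pi_\sigma b_\sigma^m\Psi\|^2\le d\sum_\sigma\sum_Q\|\Pi_\sigma M_Q\Psi\|^2\\
&=d\sum_Q\|M_Q\Psi\|^2=\frac{d}{2^N}\sum_\sigma\|b_\sigma^m\Psi\|^2 .
\end{split}
\end{equation}
With Eq.~\eqref{eq:fixed}, we find $u_m^{1/m}\le eN\Lambda T/(\sqrt2\,m)$.

Third, we pass from $u_m$ to $u_1$. Because $[b,b^\dagger]=\sum_\alpha w_\alpha^2Z_\alpha\le W^2$,
\begin{equation}
u_k^2=\langle b^\dagger b^k\Psi|b^{k-1}\Psi\rangle\le u_{k-1}\sqrt{u_{k+1}^2+W^2u_k^2}.
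\end{equation}
The ratios $r_k=u_k/u_{k-1}$ thus satisfy $r_{k+1}^2\ge r_k^2-W^2$ whenever $u_k>0$. If $u_1^2>(m-1)W^2$, induction shows that $r_k^2\ge u_1^2-(m-1)W^2$ for all $k\le m$. Multiplying these ratios, we obtain in every case
\begin{equation}
u_1^2\le(m-1)W^2+u_m^{2/m}.
\end{equation}
Set $\mu=(\Lambda TN/W)^{2/3}$ and $m=\lceil\mu\rceil$. If $2m\le N$, then $u_1^2\le(1+e^2/2)W^2\mu$, so $2u_1\le5W\sqrt\mu$. This is Eq.~\eqref{eq:weighted}. If $2m>N$, then $\mu>N/2-1\ge N/6$. In that case even the best $\sigma$ gains at most $W\sqrt{2N\log2}\le5W\sqrt\mu$ on average, by the maximal inequality for sub-Gaussian sums.

For Gaussian couplings, reveal all magnitudes $|J_\alpha|$ for free and set $\chi_\alpha=-\mathrm{sign}\,J_\alpha$. Split $-\sqrt NH_c$ into slices $k=1,2,\dots$, where slice $k$ keeps the weights $\sqrt N|J_\alpha|$ that lie in $(k-1,k]$. It has $\Lambda=k$ and $\E W^2\le N^2\eta_k$, with $\eta_k=\E[g^2;\,k-1<|g|\le k]$ for a standard Gaussian $g$. Equation~\eqref{eq:weighted} and Jensen's inequality yield
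\begin{equation}
N^{3/2}\,\E\,\cE(\sigma)\le5NT^{1/3}\sum_{k\ge1}(k\eta_k)^{1/3}.
\end{equation}
The series converges, which proves Eq.~\eqref{eq:qlower}.

The cube root is attained by a single QAOA-like layer acting on a dilute state, in the spirit of van Dam's oracle interrogation~\cite{vandam}. Fix $0<f\le1/2$ and prepare every qubit in $\sqrt{1-f}\,|0\rangle+\sqrt f\,|1\rangle$. With $q_i=|1\rangle\langle1|_i$, apply
\begin{equation}
\exp\Big(i\vartheta\sum_{i<j}\chi_{ij}q_iq_j\Big),\qquad\vartheta=(fN)^{-1/2}.
\label{eq:layer}
\end{equation}
Then measure $\sigma_i=e^{-i\pi/4}\ell_i+e^{i\pi/4}\ell_i^\dagger$, where $\ell_i=|0\rangle\langle1|_i$. In the final state, the expectation of $\ell_i\ell_j^\dagger$ does not depend on $\chi_{ij}$, while that of $\ell_i\ell_j$ is
\begin{equation}
f(1-f)\,e^{i\vartheta\chi_{ij}}\prod_{k\ne i,j}\big(1-f+fe^{i\vartheta(\chi_{ik}+\chi_{jk})}\big).
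\end{equation}
Averaging over the signs gives
\begin{equation}
\E[\chi_{ij}\sigma_i\sigma_j]=2f(1-f)\sin\vartheta\,(1-f\sin^2\vartheta)^{N-2}.
\end{equation}
The magnitudes are independent of the signs and have mean $\sqrt{2/(\pi N)}$. Hence $\E\,\cE(\sigma)\to\sqrt{2/\pi}\,e^{-1}(1-f)\sqrt f$.

All but an exponentially small weight of the state has at most $L=\lceil2fN\rceil$ occupied sites. On that subspace, a uniform superposition over pairs of positions in the list of occupied sites block-encodes $L^{-2}\sum_{i<j}\chi_{ij}q_iq_j$ with $O(1)$ queries. Evolving a block-encoded Hamiltonian for time $t$ to error $\delta$ takes $O(t+\log\delta^{-1})$ uses of the encoding~\cite{lowchuang}. So Eq.~\eqref{eq:layer} costs $O(\vartheta L^2+\log N)\le Cf^{3/2}N^{3/2}$ queries at error $1/N$, and this error changes $\E\,\cE$ by $O(1/N)$. Choosing $f=c\,\tau^{2/3}$ proves (iii).

Several conclusions follow. First, fix any target $0<\cE_0<P$. Since $|\cE|\le\|J\|/2$, reaching $\cE_0$ with probability tending to one implies $\E\,\cE\ge\cE_0-o(1)$. The query complexity of this task is therefore $\Theta(N^{3/2})$ for quantum algorithms and $\Theta(N^2)$ for classical ones, with no logarithmic factors. As $\cE_0\to P$, a classical algorithm needs $0.42N^2$ queries, or $84\%$ of all couplings. Second, no quantum algorithm can enlarge this speedup, whatever its ansatz, and below the scale $N^{3/2}$ the best quantum performance is fixed up to a constant by (ii) and (iii). Third, the advantage rests on coherent access to $J$. It disappears if $N^2$ numbers must be loaded for a single run, whereas (i) bounds the total gate count if the couplings are generated by a short circuit.

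Finally, our results leave the numerical comparison of Ref.~\cite{sels} intact and do not decide whether the QAOA converges as $\log(p)/p$. We have also not shown that the dependence on $\epsilon$ in Eq.~\eqref{eq:upper} is optimal, nor bounded how large $N$ must be for a given $\epsilon$, as Ref.~\cite{herman} does classically.

\begin{thebibliography}{99}
\bibitem{albash} T.~Albash and D.~A. Lidar, Rev. Mod. Phys. \textbf{90}, 015002 (2018).
\bibitem{farhi} E.~Farhi, J.~Goldstone, and S.~Gutmann, arXiv:1411.4028.
\bibitem{parisi} G.~Parisi, Phys. Rev. Lett. \textbf{43}, 1754 (1979).
\bibitem{ac} A.~Auffinger and W.-K. Chen, Ann. Probab. \textbf{45}, 4617 (2017).
\bibitem{montanari} A.~Montanari, \emph{Optimization of the Sherrington-Kirkpatrick Hamiltonian}, FOCS 2019, arXiv:1812.10897.
\bibitem{ams} A.~El~Alaoui, A.~Montanari, and M.~Sellke, \emph{Optimization of mean-field spin glasses}, Ann. Probab. \textbf{49}, 2922 (2021).
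\bibitem{herman} D.~Herman, S.~Chakrabarti, J.~L. Kim, and G.~Ozgul, \emph{A fully polynomial approximation algorithm for the Sherrington-Kirkpatrick model}, arXiv:2611.05446.
\bibitem{oaiqaoa} OpenAI, \emph{QAOA attains the SK ground-state energy in the thermodynamic-first limit}, preprint (2026).
\bibitem{spinboson} S.~Boulebnane \emph{et al.}, \emph{Spin-boson mapping of the quantum approximate optimization algorithm}, arXiv:2505.07929.
\bibitem{sels} D.~Sels and F.~Morone, \emph{Absence of quantum advantage for approximate spin glass optimization}, arXiv:2607.08708.
\bibitem{brandao} F.~G. S.~L. Brand\~ao, R.~Kueng, and D.~Stilck Fran\c{c}a, Quantum \textbf{6}, 625 (2022).
\bibitem{sanders} Y.~R. Sanders \emph{et al.}, PRX Quantum \textbf{1}, 020312 (2020).
\bibitem{cgw} Y.~Chen, A.~Gily\'en, and R.~de~Wolf, \emph{A quantum speed-up for approximating the top eigenvectors of a matrix}, arXiv:2405.14765.
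\bibitem{chl} W.-K. Chen, M.~Handschy, and G.~Lerman, Probab. Theory Relat. Fields \textbf{171}, 53 (2018), Proposition~3.
\bibitem{hbchen} H.-B. Chen, \emph{FRSB in the SK spin glass: convergence to full-interval support at zero temperature}, arXiv:2607.18032, Theorem~1.3.
\bibitem{oaisupport} OpenAI, \emph{Full support of the zero-temperature Sherrington-Kirkpatrick order parameter}, preprint (2026), Theorem~1.1.
\bibitem{ko} R.~Kothari and R.~O'Donnell, \emph{Mean estimation when you have the source code; or, quantum Monte Carlo methods}, arXiv:2208.07544.
\bibitem{dwork} C.~Dwork, M.~Naor, T.~Pitassi, and G.~N. Rothblum, \emph{Differential privacy under continual observation}, STOC 2010.
\bibitem{chan} T.-H.~H. Chan, E.~Shi, and D.~Song, ACM Trans. Inf. Syst. Secur. \textbf{14}, 26 (2011).
\bibitem{jm} A.~Javanmard and A.~Montanari, Inf. Inference \textbf{2}, 115 (2013).
\bibitem{bmn} R.~Berthier, A.~Montanari, and P.-M. Nguyen, Inf. Inference \textbf{9}, 33 (2020).
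\bibitem{mw} A.~Montanari and Y.~Wu, \emph{Statistically optimal first order algorithms: a proof via orthogonalization}, arXiv:2201.05101.
\bibitem{beals} R.~Beals \emph{et al.}, \emph{Efficient distributed quantum computing}, Proc. R. Soc. A \textbf{469}, 20120686 (2013).
\bibitem{zhandry} M.~Zhandry, \emph{How to record quantum queries, and applications to quantum indifferentiability}, CRYPTO 2019.
\bibitem{vandam} W.~van Dam, \emph{Quantum oracle interrogation}, FOCS 1998.
\bibitem{lowchuang} G.~H. Low and I.~L. Chuang, Quantum \textbf{3}, 163 (2019).
\end{thebibliography}

\end{document}
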